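\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[A naked singularity from smooth vacuum data]{A naked singularity from smooth data for the Einstein vacuum equations in six dimensions}
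\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{83C75, 35Q76, 35B44, 83E15}
\keywords{Naked singularity, cosmic censorship, Einstein vacuum equations, wave maps, modulation theory}

\begin{abstract}
We study the Einstein vacuum equations in dimension $5+1$ with two compact dimensions, and the $(3+1)$-dimensional Einstein--wave map system with hyperbolic target to which they reduce. We construct $C^\infty$ data, equal to Schwarzschild data outside a compact set, whose development has two features: (i) a solitary wave drifts to the singular end of its branch in finite time, and the curvature blows up faster than the self-similar rate; (ii) no trapped sphere forms and future null infinity is incomplete, so that the singularity is naked. The earlier constructions of vacuum naked singularities known to us start from data of finite H\"older regularity.
\end{abstract}

\maketitle
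\tableofcontents

\section{Introduction}

This paper concerns the Einstein vacuum equations
\begin{equation}\label{vac}
\text{(Vacuum)}\qquad \Ric(\mathbf g)=0
\end{equation}
in dimension $5+1$, with Cauchy data on $\R^3\times\T^2$ which are asymptotic to a flat product. The question is whether a singularity that is visible from infinity can form from infinitely differentiable data. We show that it can. The proof uses an expansion to arbitrary order, as in the work of G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} on the growth of Sobolev norms for the half-wave equation. We do not look for a self-similar collapse, but move a solitary wave slowly along a branch which has a singular end.

\subsection{The Einstein--wave map system}

For $a>0$, equip $\R^2$ with the hyperbolic metric $h=d\phi^2+e^{2a\phi}d\chi^2$. The Einstein--wave map (or axion--dilaton) system for a $(3+1)$-dimensional metric $g$ and a map $\Phi=(\phi,\chi)$ is
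\begin{equation}\label{EWM}
\Ric(g)=2\,\Phi^*h,\qquad \Box_g\phi=a e^{2a\phi}\,\nabla^\mu\chi\nabla_\mu\chi,\qquad \nabla^\mu(e^{2a\phi}\nabla_\mu\chi)=0 .
\end{equation}
When $a=2$, a pair $(g,\Phi)$ solves \eqref{EWM} if and only if
\begin{equation}\label{lift}
\mathbf g=g+e^{-2\phi}dz_1^2+e^{2\phi}(dz_2+2\chi\,dz_1)^2,\qquad z\in\T^2,
\end{equation}
solves \eqref{vac}. This classical Kaluza--Klein reduction is recalled in Appendix \ref{appA}. Smooth data satisfying the constraints have a unique maximal globally hyperbolic development \cite{CBG}.

Our solutions are spherically symmetric, with $\Phi$ constant on each sphere. The area radius is denoted by $r$, and the Hawking mass $m$ is defined by
$$1-\frac{2m}{r}=g(\nabla r,\nabla r).$$
The system is invariant under constant rescalings of $g$ and under the isometries of $h$.

\subsection{Naked singularities}

The weak cosmic censorship conjecture \cite{Pe,Ch99b} states that the development of generic asymptotically flat data has a complete future null infinity. We use the notion of incompleteness of \cite{Ch99b,RS}. Take an outgoing null cone along which $r\to\infty$, an affine generator $\ell$ of this cone, and the ingoing null normal $\underline\ell$ to its spheres, normalized so that $g(\ell,\underline\ell)$ is constant. We say that \emph{future null infinity is incomplete} if the future geodesics with initial velocity $\underline\ell$ have uniformly bounded affine length in the maximal development, as their initial point tends to infinity.

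Christodoulou showed that the word ``generic'' cannot be omitted for the Einstein--scalar field system \cite{Ch94}. He then proved the conjecture for that system in spherical symmetry, in a class of rough data \cite{Ch99a}. Regularity matters in both results. It is therefore a basic question whether exceptional data still exist in the class $C^\infty$, above all in vacuum, where the singularity cannot be blamed on the matter model.

\subsection{The self-similar program}

The examples of \cite{Ch94} are self-similar near the singular point. Across the past light cone of that point, the scalar field is only of class $C^{1,\alpha}$ with $\alpha<\frac12$. An and Zhang \cite{AZ} obtained related self-similar vacuum examples in dimension $4+1$. Rodnianski and Shlapentokh-Rothman \cite{RS,SR} constructed vacuum naked singularities in dimension $3+1$. These are again of class $C^{1,\alpha}$ across the past cone, with $\alpha$ small.

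Smooth examples are known for matter which forms singularities already without gravity: dust \cite{Ch84}, perfect fluids with small sound speed \cite{GHJ}, and, at the level of self-similar profiles, equivariant wave maps into $\mathbb S^3$ \cite{BW}. For the scalar field, Reiterer and Trubowitz \cite{RT} gave a computer-assisted construction of Choptuik's solution \cite{Cho} in a neighborhood of the past of the singular point, and Cicortas and Kehle \cite{CK} constructed discretely self-similar exterior regions. For \eqref{EWM}, a smooth self-similar solution was found numerically in \cite{EHH}. There is also numerical evidence for naked singularities in the evolution of black strings \cite{LP}.

\subsection{Concentration along a singular branch}

The half-wave equation has a branch of traveling waves which degenerates as the speed tends to $1$. The idea of \cite{GLPR} is to produce concentration by moving a wave along this branch. The motion is driven by a second wave, and the coupling comes from the algebraic tails of the profiles. The proof uses an expansion in slow variables to an arbitrary order $N$. It is closed by an integration from the asymptotic end, with an energy inequality whose polynomial loss does not depend on $N$.

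The system \eqref{EWM} has a singular branch too. Its members are the solutions with static metric, $\phi=\phi(r)$, and $\chi$ linear in time. They have a regular core of arbitrary radius $\lambda$. As $\lambda\to0$ they converge, with an error that is algebraic in $\lambda/r$, to the explicit solution
\begin{equation}\label{sing}
g_*=(2-\kappa)\big(-r^{2-2\kappa}dt^2+dr^2\big)+r^2d\omega^2,\qquad \phi_*=-\frac\kappa a\log r,\qquad \chi_*=p_*t,
\end{equation}
where
\begin{equation}\label{kappa}
\kappa=\frac{a^2}{a^2+2}\in(0,1),\qquad p_*=\frac{\sqrt{a^2+4}}{a^2+2}.
\end{equation}
In \eqref{sing}, light travels from $r=0$ to the radius $r$ in the finite time $r^\kappa/\kappa$. The natural time scale of the core is therefore $\lambda^\kappa$. A core with $\lambda(t)=e^{-1/|t|}$ moves very slowly on this scale, and yet it reaches the end of the branch at $t=0$.

\subsection{Statement of the result}

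\begin{theorem}[Naked singularity from smooth data]\label{main}
Let $a>0$ and $\nu>0$. There are spherically symmetric Cauchy data for \eqref{EWM} on $\R^3$, with maximal future development $(\M,g,\Phi)$, such that the following holds.

\noindent{\it 1. Initial data}: the data are $C^\infty$ and complete. Outside a compact set, $d\Phi=0$ and the data are those of a time-symmetric slice of a Schwarzschild spacetime.

\noindent{\it 2. Concentration}: the center is a timelike geodesic of finite length. If $\tau$ is the proper time remaining along it, then for some $C>0$,
\begin{equation}\label{rate}
\Scal(g)=-\frac{C+o(1)}{\big(\tau\,|\log\tau|^{1+\frac1\nu}\big)^{a^2+2}}\qquad\text{as }\tau\to0 .
\end{equation}

\noindent{\it 3. Visibility}: $\sup_{\M}2m/r<1$, and future null infinity is incomplete. The future boundary of $\M$ is an outgoing null cone issued from the singularity, on which $r$ ranges over $(0,\infty)$. The solution extends in a $C^\infty$ way across this cone.
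\end{theorem}

\begin{corollary}[The vacuum case]\label{cor}
There are complete $C^\infty$ Cauchy data for \eqref{vac} on $\R^3\times\T^2$ with the following properties. Outside a compact set, they are the product of a time-symmetric Schwarzschild slice and a flat torus. In their maximal future development, the Kretschmann scalar tends to $+\infty$ along a timelike geodesic of finite length whose past meets the initial slice in a bounded set, and future null infinity is incomplete.
\end{corollary}

Products with flat tori give the same statement in every spacetime dimension at least six.

\subsection{Comments on the result}

To our knowledge, Corollary \ref{cor} is the first proof, in any dimension, that smooth vacuum data which are flat at infinity can form a naked singularity.

\smallskip
\noindent 1. {\it Regularity}. In \cite{Ch94,AZ,RS,SR}, a loss of smoothness is present in the data and travels along the ingoing cone to the singular point. Here the solution is $C^\infty$ across both light cones of the singular point. The reason is that $\lambda(t)$ vanishes to infinite order at $t=0$.

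\smallskip
\noindent 2. {\it The rate}. A self-similar collapse has curvature of size $\tau^{-2}$. The rate \eqref{rate} is faster, and different values of $\nu$ give non-isometric spacetimes. For supercritical dispersive equations, this kind of concentration of a static profile onto a singular one is called type II blow-up, see \cite{MRR,Co}. Prescribing the rate in advance goes back to \cite{KST}. The link between the rate and the radiation is studied in \cite{JLR}, and smooth blow-up with a continuum of rates is studied for the critical wave equation in \cite{Ka}.

\smallskip
\noindent 3. {\it The radius as evolution variable}. As in \cite{GLPR}, we control the remainder of the expansion by an energy estimate, but we do not integrate in time. A spherically symmetric problem is hyperbolic in $r$ as well as in $t$, and we integrate in $r$, starting from $r=0$. The incoming wave which drives the core is then an output of the construction. No coercivity or stability property of the solitary wave is needed. The resulting existence argument is of Fuchsian type, compare \cite{Re}.

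\smallskip
\noindent 4. {\it What is not proved}. The data are specially prepared and we claim no stability, so the generic form of cosmic censorship is not contradicted. The compact dimensions are essential in Corollary \ref{cor}. The curvature of the target is essential in Theorem \ref{main}: for $a=0$, where the solitary waves are those of Wyman \cite{Wy}, one has $\kappa=0$ and the construction fails. In particular, we do not treat smooth data for
\begin{itemize}
\item the vacuum equations in dimensions $3+1$ and $4+1$;
\item the Einstein equations coupled to a single free scalar field.
\end{itemize}

\subsection{Strategy of the proof}

\noindent{\bf Step 1:} {\it The branch}. In scale invariant variables, the solitary waves form one orbit of an autonomous system in $s=\log r$. A first integral and a monotone quantity show that this orbit converges to \eqref{sing}.

\smallskip
\noindent{\bf Step 2:} {\it Slow modulation}. We set $\lambda(t)=\exp(-|t|^{-\nu})$ and expand in powers of $\lambda^\kappa$. The linearized equation has one mode which grows at spatial infinity. We cancel it at first order by the choice of $\pa_t\phi$ at the center. At higher orders there is no solvability condition. The error at order $N$ is $O(r^{N\kappa})$, uniformly in $t\in\R$, together with all its time derivatives.

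\smallskip
\noindent{\bf Step 3:} {\it Integration from $r=0$}. The remainder satisfies an energy inequality of the form $\frac{d}{dr}\mathcal G\leq\frac Cr\mathcal G+O(r^{N\kappa-1})$ for small $r$. The constant $C$ depends neither on $N$ nor on the number of derivatives. One large $N$ therefore gives a $C^\infty$ solution for $r<r_0$.

\smallskip
\noindent{\bf Step 4:} {\it Asymptotic flatness}. We choose a spacelike slice just below the outgoing cone of the singularity, and cut off the matter in a thin layer. The total mass is then less than half of the radius of the layer. This prevents trapping all the way to null infinity.

\smallskip
These steps occupy Sections \ref{sec2} to \ref{sec5}. Appendix \ref{appA} contains the algebra of the reduced equations, and Appendix \ref{appB} the proof of regularity at the center.

\medskip
\noindent{\bf Notations}. We always write $r=e^s$ and $\la s\ra=\sqrt{1+s^2}$. The metric of the unit sphere is $d\omega^2$. Norms and inner products of derivatives of $\Phi$ refer to $h$. We identify $\C^2\times\R^2$ with the Euclidean space $\R^6$. Constants may depend on $a$ and $\nu$, and we fix
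$$\gamma=\tfrac13\min(\kappa,1-\kappa).$$

\section{Existence and properties of solitary waves}\label{sec2}

\subsection{The equations as an evolution in the radius}

We write
\begin{equation}\label{ansatz}
g=wr^2\Big(-\frac{dt^2}{c^2}+ds^2\Big)+r^2d\omega^2,\qquad d\phi+ie^{a\phi}d\chi=\frac Pc\,dt+X\,ds,
\end{equation}
where $w,c>0$ and $P,X\in\C$ depend on $(t,s)$. Thus $2m/r=1-1/w$, and the radial light rays satisfy $dt/ds=\pm c$. Consider the system
\begin{equation}\label{sys}
\left\{\begin{aligned}
\pa_sP&=c\,\pa_tX+(2-w)P+ia\,(X\Im P-P\Im X),\\
\pa_sX&=c\,\pa_tP-wX+ia\,(P\Im P-X\Im X),\\
\pa_sw&=w\,(1-w+|P|^2+|X|^2),\\
\pa_sc&=(2-w)\,c .
\end{aligned}\right.
\end{equation}

\begin{lemma}[Reduction]\label{red}
Let $(P,X,w,c)$ be a smooth solution of \eqref{sys} on $\R\times(-\infty,s_0)$ with $w,c>0$. Assume that for every $t$,
\begin{equation}\label{D}
\mathcal D:=\pa_tm-\frac{r\Re(P\overline X)}{cw}\longrightarrow0\qquad\text{as }s\to-\infty .
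\end{equation}
Then \eqref{ansatz} defines a smooth solution $(g,\Phi)$ of \eqref{EWM}.
\end{lemma}

The proof is given in Appendix \ref{appA}.

\subsection{The profile and its singular limit}

A time independent triple $(P,X,w)=(ip,-q,W)$, with $p,q$ real, solves the first three equations of \eqref{sys} if and only if
\begin{equation}\label{ode}
p'=(2-W-aq)p,\qquad q'=-Wq+ap^2,\qquad W'=W(1-W+p^2+q^2).
\end{equation}
The equilibrium $(0,0,1)$ is Minkowski space. The solution \eqref{sing} corresponds to $c=r^\kappa$ and to the equilibrium $(p_*,q_*,W_*)$, where
$$q_*=\frac\kappa a=\frac a{a^2+2},\qquad W_*=2-\kappa=1+\frac{2q_*}a .$$

\begin{proposition}[The solitary wave]\label{soliton}
There is a solution $(p,q,W)(y)$ of \eqref{ode} on $\R$, with $p,q>0$ and $W>1$, such that
\begin{align}
&p=e^y+O(e^{3y}),\quad q=O(e^{2y}),\quad W=1+O(e^{2y})&&\text{as }y\to-\infty,\label{minus}\\
&(p,q,W)=(p_*,q_*,W_*)+O(e^{-y/2})&&\text{as }y\to+\infty.\label{plus}
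\end{align}
These expansions can be differentiated any number of times. The eigenvalues of the linearization of \eqref{ode} at $(p_*,q_*,W_*)$ have real part less than $-\frac12$.
\end{proposition}

\begin{proof}
{\bf Step 1:} The orbit. The eigenvalues at $(0,0,1)$ are $1,-1,-1$. We take the half of the unstable manifold on which $p>0$. After a translation in $y$, it satisfies \eqref{minus}. Integrating from $-\infty$ the equation for $q$ and the identity
$$\Big(1-\frac1W\Big)'+\Big(1-\frac1W\Big)=\frac{p^2+q^2}W,$$
we find that $q>0$ and $W>1$.

\smallskip
\noindent{\bf Step 2:} A first integral. By \eqref{ode}, the function $I=q-\frac a4(W-1+p^2+q^2)$ satisfies $I'=-WI$. It tends to $0$ at $-\infty$, so it vanishes identically:
\begin{equation}\label{first}
W-1+p^2+q^2=\frac{4q}a .
\end{equation}
Hence $q<4/a$, and the orbit is bounded and global. Eliminating $p$ gives
\begin{equation}\label{planar}
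q'=-(q+a)W+4q-aq^2+a,\qquad W'=2W\Big(1-W+\frac{2q}a\Big).
\end{equation}

\smallskip
\noindent{\bf Step 3:} Convergence. We use a monotone quantity, in the spirit of B\"ohm's study of cohomogeneity one Einstein metrics \cite{Bo}. Let
$$\mathcal H=\frac{W^{a^2+2}\,p^2}{(q+a)^{2(a^2+3)}}.$$
In $\mathcal H'/\mathcal H$ the terms containing $W$ cancel, and
$$\frac{\mathcal H'}{\mathcal H}=\frac{2(a^2+4)}a(q+a)-2(a^2+3)\frac{4q-aq^2+a}{q+a}=\frac{2\big((a^2+2)q-a\big)^2}{a(q+a)} .$$
So $\mathcal H$ increases to a finite positive limit. The $\omega$-limit set is invariant and $\mathcal H$ is a positive constant on it. Therefore $q\equiv q_*$ on this set. The first equation of \eqref{planar} then gives $W=W_*$, and \eqref{first} gives $p=p_*$. Hence the orbit converges to $(p_*,q_*,W_*)$.

\smallskip
\noindent{\bf Step 4:} The rate. Since $p_*\neq0$, we may use $(q,W,I)$ as coordinates near the limit. The linearization is then block triangular, with diagonal blocks
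$$\begin{pmatrix}W_*&-(q_*+a)\\ 4W_*/a&-2W_*\end{pmatrix}\qquad\text{and}\qquad -W_* .$$
The first block has trace $-W_*$ and determinant $2W_*$. As $1<W_*<2$, its eigenvalues are not real, and their real part is $-W_*/2<-\frac12$. This proves \eqref{plus}. Derivatives are estimated by differentiating \eqref{ode}.
\end{proof}

Let $\Gamma>0$ be the solution of $\Gamma'=(2-W)\Gamma$ with $e^{-\kappa y}\Gamma(y)\to1$ at $+\infty$. For some $\Gamma_->0$,
\begin{equation}\label{Gamma}
\Gamma=e^{y}\big(\Gamma_-+O(e^{2y})\big)\ \text{ at }-\infty,\qquad \Gamma=e^{\kappa y}\big(1+O(e^{-y/2})\big)\ \text{ at }+\infty,
\end{equation}
and these expansions can be differentiated. The solitary wave with core radius $\lambda$ is obtained by taking $y=\log(r/\lambda)$ and $c=\lambda^\kappa\Gamma(y)$.

\subsection{The linearized operator}

For $Y=(P,X,w,b)\in\C^2\times\R^2$, set $JY=(X,P,0,0)$ and
$$F(y,Y)=\begin{pmatrix}(2-w)P+ia(X\Im P-P\Im X)\\ -wX+ia(P\Im P-X\Im X)\\ w(1-w+|P|^2+|X|^2)\\ (W(y)-w)\,b\end{pmatrix}.$$
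The matrix $J$ is symmetric, and $F$ is a polynomial in $Y$. The profile
$$Q=(ip,-q,W,1)$$
satisfies $Q'=F(y,Q)$. Let $\LL(y)=\pa_YF(y,Q(y))$, and let $\mathcal U(y,y')$ be the propagator of $Z'=\LL Z$.

\begin{lemma}[Growth of the linearized flow]\label{prop}
We have
\begin{align*}
|\mathcal U(y,y')|&\lesssim e^{(1+\gamma)(y-y')}&&\text{for }y'\le y\le0,\\
|\mathcal U(y,y')|&\lesssim e^{(\kappa+\gamma)(y-y')}&&\text{for }0\le y'\le y .
\end{align*}
\end{lemma}

\begin{proof}
For real $\xi,\eta$,
\begin{equation}\label{odd}
\LL(\xi,i\eta,0,0)=\big((2-W)\xi,\ i[ap\,\xi+(aq-W)\eta],\ 0,\ 0\big).
\end{equation}
The complementary subspace, with coordinates $(\Im P,-\Re X,w,b)$, is also invariant. On it $\LL$ is block triangular, and its diagonal blocks are the linearization of \eqref{ode} and $0$. So $\LL(-\infty)$ has the eigenvalues $1,1,-1,-1,-1,0$. The eigenvalues of $\LL(+\infty)$ are $\kappa$, $2\kappa-2$, $0$, and three numbers with negative real part. Since $\LL$ converges exponentially at both ends, the bounds follow from Gronwall's lemma.
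\end{proof}

\section{The approximate solution}\label{sec3}

\subsection{Renormalization and slow variables}

Fix a smooth nondecreasing function $L:(-\infty,0)\to[1,\infty)$ which is constant for $t\le-1$ and equal to $|t|^{-\nu}$ for $t\ge-\frac12$. Each derivative of $L$ is bounded by a constant times a power of $L$. For $t<0$, set
\begin{equation}\label{slow}
\lambda=e^{-L(t)},\qquad y=s+L(t),\qquad c_0=\lambda^\kappa\Gamma(y)=r^\kappa e^{-\kappa y}\Gamma(y).
\end{equation}
For $t\geq0$ we set $y=+\infty$. This means that $Q$, $W$ and $\LL$ take their limit values and that $c_0=r^\kappa$. With $c=c_0b$, the system \eqref{sys} becomes
\begin{equation}\label{Y}
\Psi(Y):=\pa_sY-c_0\,b\,J\pa_tY-F(y,Y)=0 .
\end{equation}

\subsection{Admissible functions}

\begin{definition}[Admissible function]
Let $n\geq0$. The class $\A_n$ consists of the finite sums of functions of the form
$$\pi(t)\,\lambda(t)^{n\kappa}\,G(y),\qquad t<0,$$
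where $\pi$ is a polynomial in $L',L'',\dots$ without constant term, and $G$ is a smooth scalar or vector function such that, for all $j\geq0$,
\begin{equation}\label{adm}
|G^{(j)}(y)|\lesssim_j e^{ny}\ \text{ for }y\le0,\qquad |G^{(j)}(y)|\lesssim_j e^{(n\kappa-\gamma)y}\ \text{ for }y\ge0 .
\end{equation}
These functions are extended by $0$ to $t\geq0$. We write $\A_{\geq n}$ for the finite sums of elements of the classes $\A_{n'}$, $n'\geq n$.
\end{definition}

For example, $\pa_t[Q(y)]=L'Q'(y)$ belongs to $\A_0$.

\begin{lemma}[Properties of admissible functions]\label{stab}\

\noindent{\rm(i)} We have $\pa_t\A_n\subset\A_n$, $\A_n\A_{n'}\subset\A_{n+n'}$ and $c_0\A_n\subset\A_{n+1}$. Multiplication by a component of $Q$ preserves $\A_n$.

\noindent{\rm(ii)} If $n\geq2$ and $f\in\A_n$, there is $T\in\A_n$ with $(\pa_s-\LL)T=f$.

\noindent{\rm(iii)} The functions $Q(y)$, $c_0$, and any $f\in\A_{\geq n}$ with $n\geq1$, are smooth on $\R^2$. Such an $f$ vanishes for $t\notin(-1,0)$. For every $k\geq0$ there is $d$ such that, for $t\in\R$ and $s\le0$,
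\begin{equation}\label{size}
|\pa_t^kQ|\lesssim\la s\ra^{d},\qquad |\pa_t^kc_0|\lesssim\la s\ra^dr^\kappa,\qquad |\pa_t^kf|\lesssim\la s\ra^dr^{n\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Property (i) follows from $\pa_t\lambda=-L'\lambda$, $\pa_ty=L'$ and \eqref{Gamma}.

For (ii), let $f=\pi\lambda^{n\kappa}G$. Take $T=\pi\lambda^{n\kappa}Z$ with
$$Z(y)=\int_{-\infty}^y\mathcal U(y,y')G(y')\,dy' .$$
For $n\geq2$ we have $n>1+\gamma$ and $n\kappa-\gamma>\kappa+\gamma$. By Lemma \ref{prop}, the integral converges and $Z$ satisfies \eqref{adm} with $j=0$. The equation $Z'=\LL Z+G$ gives the bounds on the derivatives.

For (iii), recall that $\lambda=re^{-y}$ and $\gamma\le1-\kappa$. For $n\geq1$, \eqref{adm} therefore gives
$$\lambda^{n\kappa}|G^{(j)}(y)|\lesssim r^{n\kappa}e^{-\gamma|y|}.$$
The derivatives of positive order of $Q(y)$ and of $e^{-\kappa y}\Gamma(y)$ are also $O(e^{-\gamma|y|})$. The factor $\pi$ and the time derivatives cost powers of $L$. Since $L\le|s|+|y|$,
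$$L^de^{-\gamma|y|}\lesssim\la s\ra^de^{-\gamma|y|/2}.$$
This proves \eqref{size} for $t<0$. As $t\uparrow0$, we have $y\to+\infty$ locally uniformly in $s$. The factor $e^{-\gamma|y|/2}$ then shows that all derivatives in $(t,s)$ match those of the extension to $t\geq0$. Finally, $\pi=0$ for $t\le-1$.
\end{proof}

\subsection{Construction of the approximate solution}

\begin{proposition}[Expansion to any order]\label{approx}
There are $T_n\in\A_n$, $n\geq1$, such that for every $N\geq1$,
$$Y^{(N)}=Q(y)+\sum_{n=1}^NT_n\qquad\text{satisfies}\qquad\Psi(Y^{(N)})\in\A_{\geq N+1}.$$
Moreover,
\begin{equation}\label{T1}
T_1=L'\lambda^\kappa\,\big(\xi(y),i\eta(y),0,0\big),\qquad \xi=(q_*-q)\Gamma,
\end{equation}
where $\eta$ is real and $\eta^{(j)}=O(e^{2y})$ at $-\infty$ for all $j$.
\end{proposition}

\begin{proof}
{\bf Step 1:} The first correction. We have
$$\Psi(Q)=-c_0J\pa_tQ=-L'\lambda^\kappa\,\Gamma\,(-q',ip',0,0)\in\A_1 .$$
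By \eqref{odd}, a function of the form \eqref{T1} solves $(\pa_s-\LL)T_1=-\Psi(Q)$ if
$$\xi'=(2-W)\xi-\Gamma q',\qquad \eta'=(aq-W)\eta+ap\,\xi+\Gamma p' .$$
The solutions of the first equation are $(\mathrm{const}-q)\Gamma$. They are all $O(e^y)$ at $-\infty$. We choose the constant $q_*$, which removes the mode $e^{\kappa y}$ at $+\infty$ and gives \eqref{adm} with $n=1$.

In the second equation, the source is $O(e^{2y})$ at $-\infty$ and $O(e^{(\kappa-\gamma)y})$ at $+\infty$. The coefficient $aq-W$ has the negative limits $-1$ and $2\kappa-2$. Integration from $-\infty$ thus gives a solution $\eta$ with the same bounds as the source, and likewise for the derivatives. Hence $T_1\in\A_1$.

\smallskip
\noindent{\bf Step 2:} Induction. Let $n\geq0$ and $Y^{(0)}=Q$. Assume that $T_1,\dots,T_n$ have been found, with $\Psi(Y^{(n)})=f_{n+1}+\tilde f$, $f_{n+1}\in\A_{n+1}$ and $\tilde f\in\A_{\geq n+2}$. Since $F$ is a polynomial, Lemma \ref{stab} (i) shows that for any $T\in\A_{n+1}$,
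$$\Psi(Y^{(n)}+T)-\Psi(Y^{(n)})-(\pa_s-\LL)T\in\A_{\geq n+2}.$$
Indeed, each remaining term contains a factor $T$ or $\pa_tT$, and a further factor which is $c_0$ or belongs to $\A_{\geq1}$. It remains to solve $(\pa_s-\LL)T_{n+1}=-f_{n+1}$ in $\A_{n+1}$. This is done by Step 1 if $n=0$, and by Lemma \ref{stab} (ii) if $n\geq1$.
\end{proof}

\section{Energy estimates}\label{sec4}

\subsection{Integration from the center}

Let
$$K=\sup_{y\in\R}|\LL(y)|,$$
where $|\cdot|$ is the operator norm. This number depends only on $a$. We fix $N$ with $N\kappa\geq K+3$.

\begin{proposition}[Control of the remainder]\label{exact}
There are $r_0\in(0,1)$ and a smooth solution $Y=Y^{(N)}+\e$ of \eqref{Y} on $\{t\in\R,\ 0<r<r_0\}$ such that, for every $k\geq0$,
\begin{equation}\label{eps}
\|\e(\cdot,s)\|_{H^k(\R)}\le C_k\,r^{K+2}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1:} Equation for $\e$. Let $b^{(N)}$ and $\e_b$ be the last components of $Y^{(N)}$ and $\e$. Then \eqref{Y} reads
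\begin{equation}\label{eqe}
\pa_s\e=c_0(b^{(N)}+\e_b)J\pa_t\e+\LL\e+\mathcal R(\e)-\Psi(Y^{(N)}),
\end{equation}
where
$$\mathcal R(\e)=c_0\e_bJ\pa_tY^{(N)}+F(y,Y^{(N)}+\e)-F(y,Y^{(N)})-\LL\e .$$
This is a polynomial of degree three in $\e$ without constant term. We work on $s\le0$, and $d$ denotes exponents which may depend on the number of derivatives. By \eqref{size}, the coefficients of the linear part of $\mathcal R$ are $O(\la s\ra^dr^\kappa)$, with all their time derivatives. The other coefficients of $\mathcal R$, and those of $\LL$, are $O(\la s\ra^d)$ with all their time derivatives. The source is supported in $-1\le t\le0$, so
\begin{equation}\label{source}
\|\Psi(Y^{(N)})\|_{H^k(\R)}\lesssim_k\la s\ra^dr^{(N+1)\kappa}\lesssim_kr^{K+3}.
\end{equation}

The system \eqref{eqe} is symmetric hyperbolic, with evolution variable $s$ and space variable $t$. Such a system has a local solution in $H^\infty(\R)$, which continues as long as its $W^{1,\infty}$ norm is bounded \cite[Chapter 2]{Ma}. We take $s_n\to-\infty$ and solve \eqref{eqe} with $\e(\cdot,s_n)=0$. We make the bootstrap assumption
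\begin{equation}\label{boot}
\|\e(\cdot,s)\|_{W^{1,\infty}}\le r .
\end{equation}
All the constants below are independent of $n$.

\smallskip
\noindent{\bf Step 2:} Energy inequality. Fix $k\geq2$ and set
$$\sigma=\frac\kappa{2k},\qquad D=r^\sigma\pa_t,\qquad\mathcal G_k^2=\sum_{j=0}^k\|D^j\e\|_{L^2}^2 .$$
We claim that
\begin{equation}\label{energy}
\frac12\frac d{ds}\mathcal G_k^2\le\big(K+1+C_kr^{\sigma/2}\big)\mathcal G_k^2+C_kr^{K+3}\mathcal G_k .
\end{equation}
We apply $D^j$ to \eqref{eqe} and take the scalar product with $D^j\e$. We use the Moser inequalities
\begin{align*}
\|D^j(f_1f_2)\|_{L^2}&\lesssim\|f_1\|_{L^\infty}\|D^jf_2\|_{L^2}+\|f_2\|_{L^\infty}\|D^jf_1\|_{L^2},\\
\|[D^j,f_1]Df_2\|_{L^2}&\lesssim\|Df_1\|_{L^\infty}\|D^jf_2\|_{L^2}+\|Df_2\|_{L^\infty}\|D^jf_1\|_{L^2}.
\end{align*}
They are homogeneous in $D$, so their constants do not depend on $r$. Derivatives of the known coefficients are always estimated in $L^\infty$. The contributions are as follows.
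\begin{itemize}
\item Differentiating the weights $r^{j\sigma}$ contributes at most $k\sigma\,\mathcal G_k^2\le\mathcal G_k^2$.
\item The terms $\LL D^j\e$ contribute at most $K\mathcal G_k^2$. In $[D^j,\LL]\e$, at least one $D$ falls on $\LL$. This gives $O(\la s\ra^dr^\sigma)\mathcal G_k^2$.
\item By \eqref{boot}, the term $\mathcal R(\e)$ contributes $O(\la s\ra^d(r^\kappa+r))\mathcal G_k^2$.
\item The principal term is $r^{-\sigma}c_0(b^{(N)}+\e_b)JD\e$. Since $J$ is constant and symmetric, we integrate by parts at top order. The commutator inequality and \eqref{boot} then give $O(\la s\ra^dr^{\kappa-\sigma})\mathcal G_k^2$.
\end{itemize}
All these error factors are $O(r^{\sigma/2})$. With \eqref{source}, this proves \eqref{energy}.

\smallskip
\noindent{\bf Step 3:} Conclusion. The function $r^{\sigma/2}$ is integrable in $s$ on $(-\infty,0)$. By Gronwall's lemma,
$$\mathcal G_k(s)\le C_k\int_{s_n}^se^{(K+1)(s-s')}e^{(K+3)s'}ds'\le C_kr^{K+3}.$$
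Since $k\sigma\le1$, this gives \eqref{eps}. For $k=2$, Sobolev's inequality yields $\|\e\|_{W^{1,\infty}}\le Cr^{K+2}$. This improves \eqref{boot} for $r\le r_0$, with $r_0$ independent of $n$. So the solutions exist up to $r=r_0$ and satisfy \eqref{eps} there for every $k$. Their derivatives in $s$ are locally bounded by \eqref{eqe}. By Ascoli's theorem, a subsequence converges in $C^\infty_{\rm loc}$ to the required solution.
\end{proof}

\subsection{The interior spacetime}

Let $(P,X,w,b)$ be the solution just constructed, and $c=c_0b$. After decreasing $r_0$, we have
\begin{equation}\label{bounds}
\tfrac12\le b\le2,\qquad\tfrac12\le w\le C,\qquad|\pa_t^kc|\le C_kr^{\kappa/2}\quad(k\geq0).
\end{equation}

\begin{proposition}[Interior solution]\label{interior}
The formulas \eqref{ansatz}, with $r=|x|$, define a $C^\infty$ solution of \eqref{EWM} on
$$\{(t,x)\in\R\times\R^3:\ |x|<r_0\}\setminus\{t\geq0,\ x=0\}.$$
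It satisfies $0\le2m/r\le1-1/C$, and \eqref{rate} holds along the center as $t\uparrow0$.
\end{proposition}

\begin{proof}
{\bf Step 1:} The Einstein equations. Let $t$ vary in a compact interval of $(-\infty,0)$, so that $e^y$ is comparable to $r$. By \eqref{minus}, \eqref{Gamma}, \eqref{adm}, \eqref{T1} and \eqref{eps}, the functions
\begin{equation}\label{tilde}
\tilde P=\frac Pr,\qquad\tilde X=\frac X{r^2},\qquad\tilde w=\frac{w-1}{r^2},\qquad\tilde c=\frac cr
\end{equation}
are bounded near $r=0$, with all their time derivatives, and $\tilde c$ is bounded below. So $\mathcal D=O(r^3)$ for $t<0$. For $t\geq0$ we have $\pa_tm=O(r)$ and $c\geq r^\kappa/2$, so $\mathcal D=O(r^{1-\kappa})$. Lemma \ref{red} therefore applies. Since $m\to0$ as $r\to0$, and $\pa_sm\geq0$ by \eqref{ms}, we have $m\geq0$. The upper bound on $2m/r$ follows from \eqref{bounds}.

\smallskip
\noindent{\bf Step 2:} The center. By Appendix \ref{appB}, the functions \eqref{tilde} are smooth in $(t,r^2)$ up to $r=0$, for $t<0$. In Cartesian coordinates,
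$$g=-\frac w{\tilde c^2}dt^2+|dx|^2+\tilde w\,(x\cdot dx)^2,\qquad d\phi+ie^{a\phi}d\chi=\frac{\tilde P}{\tilde c}dt+\tilde X\,x\cdot dx .$$
Hence $g$ and $\Phi$ are smooth at the center. By symmetry, the center is a geodesic.

\smallskip
\noindent{\bf Step 3:} The rate. The terms $T_n$, $n\geq2$, and $\e$ are $O(r^2)$. So at $r=0$,
$$\tilde P=\lambda^{-1}\big(i+q_*\Gamma_-L'\lambda^\kappa\big),\qquad\tilde c=\Gamma_-\lambda^{\kappa-1}.$$
By \eqref{EWM}, $\Scal(g)=2(|X|^2-|P|^2)/(wr^2)$. At the center this gives
$$\Scal(g)=-2|\tilde P|^2=-(2+o(1))\lambda^{-2}.$$
The remaining proper time is
$$\tau=\frac1{\Gamma_-}\int_t^0e^{-(1-\kappa)L}\,dt'=\frac{(1+o(1))\,\lambda^{1-\kappa}}{\Gamma_-(1-\kappa)\,\nu L^{1+1/\nu}},$$
by l'H\^opital's rule and $L'=\nu L^{1+1/\nu}$. Thus $|\log\tau|\sim(1-\kappa)L$, and $\lambda^{1-\kappa}$ is equivalent to a constant times $\tau|\log\tau|^{1+1/\nu}$. Since $2/(1-\kappa)=a^2+2$, this proves \eqref{rate}.
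\end{proof}

\subsection{Null coordinates}\label{null}

By \eqref{bounds}, for each $t_0\in\R$ and each sign, the equation
$$t(s)=t_0\pm\int_{-\infty}^sc(t(s'),s')\,ds'$$
has a unique solution. It depends smoothly on $t_0$, and $\pa t/\pa t_0=\exp(\pm\int\pa_tc\,ds')$ is bounded above and below. We may therefore define $u(t,s)$ and $v(t,s)$ as the values of $t_0$ for the outgoing and the ingoing ray through $(t,s)$. These are smooth null coordinates on $\{0<r<r_0\}$. Both tend to $t$ as $r\to0$, and
$$\pa_ur<0<\pa_vr .$$
The ray $\{u=u_0\}$ starts from a regular point of the center exactly when $u_0<0$. The ray $\{u=0\}$ starts from the first singular point.

\section{The asymptotically flat solution}\label{sec5}

\subsection{Choice of the initial data}\label{data}

Let $r_1=r_0/2$, and let $A$ be the sphere $\{u=0,\ r=r_1\}$. Fix $r_\flat$ with
$$2m(A)<r_\flat<r_1 .$$
For small $\delta>0$, choose a smooth function $\zeta$ with values in $[0,1-\delta]$, equal to $0$ for $r\le\delta$ and to $1-\delta$ for $r\geq2\delta$. Consider the hypersurface defined by
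$$\frac{dt}{ds}=\zeta(r)\,c(t,s),\qquad t=-\delta\ \text{ for }r\le\delta .$$
It is smooth and spacelike. Along it, $u$ decreases from $-\delta$ and $v$ increases from $-\delta$. Let $B$ be its sphere of radius $r_1$. By \eqref{bounds} and Gronwall's lemma, $B\to A$ as $\delta\to0$. We fix $\delta$ so small that $2m(B)<r_\flat$, and that $r>r_\flat$ on the ingoing segment
$$\mathcal C=\{v=v(B),\ u(B)\le u\le\delta\}.$$

\begin{lemma}[Truncation]\label{trunc}
There are smooth, complete, spherically symmetric data for \eqref{EWM} on $\Sigma=\R^3$ with the following properties. They agree with the data induced on the above hypersurface in a neighborhood of $\{r\le r_1\}$. For large $r$, they are time-symmetric Schwarzschild data of mass $M<r_\flat/2$, with $d\Phi=0$. On $\Sigma$ we have $0\le m\le M$, and $\pa_ur<0<\pa_vr$ away from the center.
\end{lemma}

\begin{proof}
Write the metric of the slice as $f^{-2}dr^2+r^2d\omega^2$. Let $U$ and $\dot\Phi$ be the derivatives of $r$ and $\Phi$ along the future unit normal. The second fundamental form has eigenvalues $(k_r,U/r,U/r)$, and
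$$f^2=1-\frac{2m}r+U^2 .$$
The constraint equations are equivalent to
\begin{equation}\label{constr}
\frac{dm}{dr}=\frac{r^2}2\big(|\dot\Phi|^2+f^2|\Phi_r|^2\big)-r^2U\la\dot\Phi,\Phi_r\ra,\qquad k_r=\frac{dU}{dr}+r\la\dot\Phi,\Phi_r\ra .
\end{equation}
We may thus prescribe $(\Phi,\dot\Phi,U)$, solve a linear equation for $m$, and read off $k_r$.

In the coordinates $(\phi,\chi)$, multiply $\Phi_r$ and $\dot\Phi$ by a cut-off with values in $[0,1]$, equal to $1$ near $[0,r_1]$ and to $0$ for $r\geq r_1+\delta'$. Recover $\Phi$ by integration. Keep $U$ for $r\le r_1+\delta'$, and extend it smoothly with compact support. On $[r_1,r_1+\delta']$, the coefficients of the equation for $m$ are bounded independently of $\delta'$. So $m=m(B)+O(\delta')$ there, and $m$ is a constant $M$ afterwards.

For $\delta'$ small, $2m<r_\flat$ on $r\geq r_1$. Hence $f>|U|$ everywhere, which means that $\pa_ur<0<\pa_vr$. By \eqref{constr}, this also implies that $m$ is nondecreasing. For large $r$ we have $U=k_r=0$ and $f^2=1-2M/r$.
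\end{proof}

\subsection{The exterior region}

Extend $u$ and $v$ smoothly along $\Sigma$, with nonvanishing derivatives, so that $u\to-\infty$ and $v\to+\infty$. Then $\Sigma$ is a decreasing graph $u=u_\Sigma(v)$. For a metric $g=-\Omega^2du\,dv+r^2d\omega^2$ we have $1-2m/r=-4r_ur_v/\Omega^2$. The system \eqref{EWM} becomes the semilinear system
\begin{equation}\label{dn}
\begin{gathered}
r_{uv}=-\frac{m\Omega^2}{2r^2},\qquad(\log\Omega)_{uv}=\frac{m\Omega^2}{2r^3}-\la\Phi_u,\Phi_v\ra,\\
\nabla_v(r\Phi_u)=-r_u\Phi_v,\qquad\nabla_u(r\Phi_v)=-r_v\Phi_u,
\end{gathered}
\end{equation}
where $\nabla$ is the pull-back of the connection of $h$. It is supplemented by the Raychaudhuri equations
\begin{equation}\label{ray}
\pa_u\Big(\frac{r_u}{\Omega^2}\Big)=-\frac{r|\Phi_u|^2}{\Omega^2},\qquad\pa_v\Big(\frac{r_v}{\Omega^2}\Big)=-\frac{r|\Phi_v|^2}{\Omega^2},
\end{equation}
which are propagated by \eqref{dn}. The next proof rests on the monotonicity of the Hawking mass, as in the work of Christodoulou and of Dafermos \cite{Da}.

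\begin{proposition}[Existence up to null infinity]\label{ext}
The data on $\Sigma\cap\{r\geq r_1\}$, and the data induced by the interior solution on $\mathcal C$, determine a smooth solution on
$$\mathcal Z=\{v\geq v(B),\ u_\Sigma(v)\le u\le\delta\}.$$
It satisfies $r>r_\flat$ and $0\le m\le M$, and $r\to\infty$ along each outgoing ray. Moreover, there are positive continuous functions $\alpha_0,\beta_0$ and a constant $C$ such that
\begin{equation}\label{Omega}
C^{-1}\alpha_0(v)\beta_0(u)\le\Omega^2(u,v)\le C\alpha_0(v)\beta_0(u)\qquad\text{on }\mathcal Z .
\end{equation}
\end{proposition}

\begin{proof}
Near $\mathcal C$, the solution is the interior one. Local existence and uniqueness for \eqref{dn} follow from Picard iteration along the characteristics. A smooth solution continues as long as $(\log r,\log\Omega,\phi,\chi)$ is bounded in $C^1$. So it suffices to prove such bounds for a solution defined on a bounded past subset of $\mathcal Z$.

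\smallskip
\noindent{\bf Step 1:} The mass. By \eqref{ray}, $r_u<0$ everywhere. From \eqref{dn} and \eqref{ray},
\begin{equation}\label{mass}
m_u=-\frac{2r^2r_v}{\Omega^2}|\Phi_u|^2,\qquad m_v=-\frac{2r^2r_u}{\Omega^2}|\Phi_v|^2 .
\end{equation}
The ingoing rays of $\mathcal Z$ start on $\Sigma$, and the outgoing rays start on $\Sigma\cup\mathcal C$. On a past set where $r_v\geq0$, we therefore have $r>r_\flat$ and $0\le m\le M$. Hence
\begin{equation}\label{untrapped}
-\frac{4r_ur_v}{\Omega^2}=1-\frac{2m}r\geq1-\frac{2M}{r_\flat}>0
\end{equation}
on this set. By continuity, $r_v$ never vanishes, and these bounds hold everywhere.

\smallskip
\noindent{\bf Step 2:} The metric. Set
$$\alpha=-\frac{\Omega^2}{4r_u}=\frac{r_v}{1-2m/r},\qquad\beta=\frac{\Omega^2}{4r_v}=-\frac{r_u}{1-2m/r}.$$
By \eqref{ray} and \eqref{mass},
$$\pa_u\log\alpha=\frac{2m_u}{r-2m},\qquad\pa_v\log\beta=\frac{2m_v}{r-2m}.$$
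Since $m$ is monotone along each ray, both right hand sides have integral at most $2M/(r_\flat-2M)$ in absolute value. So $\alpha$ is uniformly comparable to its value $\alpha_0(v)$ on $\Sigma$, and $\beta$ is uniformly comparable to its value $\beta_0(u)$ on $\Sigma\cup\mathcal C$. Now \eqref{Omega} follows from $\Omega^2=4\alpha\beta(1-2m/r)$ and \eqref{untrapped}. In particular, $r$, $r_u$, $r_v$ and $\log\Omega$ are bounded on bounded sets.

\smallskip
\noindent{\bf Step 3:} The map. The connection is metric, so \eqref{dn} gives
$$\big|\pa_v|r\Phi_u|\big|\le C|r\Phi_v|,\qquad\big|\pa_u|r\Phi_v|\big|\le C|r\Phi_u|$$
on bounded sets. Gronwall's lemma in the variable $u+v$ bounds $|\Phi_u|$ and $|\Phi_v|$. As $h$ is complete, $\Phi$ stays in a compact set. Integrating the equation for $\log\Omega$ along the rays then bounds its first derivatives. This proves existence on $\mathcal Z$.

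Finally, on the time-symmetric part of $\Sigma$ we have $r_v\,dv=r_u\,du=dr/2$. Hence $\int^\infty\alpha_0\,dv=\infty$. Since $r_v$ is comparable to $\alpha_0$, we get $r\to\infty$ along each outgoing ray.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1:} The development. We take the data of Lemma \ref{trunc}, which satisfy the first assertion. To the future of $\Sigma$, we use the interior solution for $v\le v(B)$, where $r\le r_1$, and Proposition \ref{ext} for $v\geq v(B)$. The two solutions agree near $\mathcal C$, because the data were not changed near $B$. Let $\M$ be the part of the resulting smooth spacetime where $u<0$. For $u_0<0$ and $v_0<\infty$, the set
\begin{equation}\label{compact}
\M\cap\{u\le u_0,\ v\le v_0\}
\end{equation}
is compact. Along future directed causal curves, $u$ and $v$ are nondecreasing and $u+v$ is increasing. Hence $\M$ is a globally hyperbolic future development of the data. The second assertion is contained in Proposition \ref{interior}.

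\smallskip
\noindent{\bf Step 2:} Maximality. Suppose that $\M$ is a proper subset of the maximal future development. Then some timelike curve issued from $\Sigma$ leaves $\M$ for the first time at a point $o$. The set $\mathcal K=J^-(o)\cap J^+(\Sigma)$ is compact.

The past directed ingoing radial ray from a point of the curve meets $\Sigma$ in $\mathcal K$. So $v$ is bounded along the curve. Since the sets \eqref{compact} are compact and $o\notin\M$, we must have $u\to0$ along the curve. Following the outgoing radial rays to the past, we see that $\mathcal K$ contains points of the center with $t\uparrow0$. By \eqref{rate}, $\Scal(g)$ is then unbounded on $\mathcal K$, which is absurd.

\smallskip
\noindent{\bf Step 3:} Visibility. The bound on $2m/r$ follows from Proposition \ref{interior} and \eqref{untrapped}. The solution was constructed in a neighborhood of $\{u=0,\ r>0\}$, and $r$ increases from $0$ to $\infty$ along this cone.

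On the cone $\{u=-\delta\}$, take the affine generator $\ell=\Omega^{-2}\pa_v$ and $\underline\ell=\pa_u$, so that $g(\ell,\underline\ell)=-\frac12$. For $v\geq v(B)$, the geodesic with initial velocity $\underline\ell$ has, in $\M$, the affine length
$$\int_{-\delta}^0\frac{\Omega^2(u,v)}{\Omega^2(-\delta,v)}\,du\le C^2\int_{-\delta}^0\frac{\beta_0(u)}{\beta_0(-\delta)}\,du ,$$
by \eqref{Omega}. This bound does not depend on $v$, so future null infinity is incomplete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $a=2$ and the metric \eqref{lift} on $\M\times\T^2$. It is a globally hyperbolic vacuum development of data of the stated form. The slice $\{z=0\}$ is a component of the fixed set of the isometry $z\mapsto-z$. Hence it is totally geodesic, and so are its translates. In particular, the geodesics of $g$ lift to geodesics of $\mathbf g$ with the same affine parameter.

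Let $e_0$ be the unit tangent of the central geodesic $\{x=0,\ z=0\}$. Complete it to an orthonormal frame with $e_1,e_2,e_3$ tangent to $\{z=0\}$. The isometry $(x,z)\mapsto(-x,-z)$ fixes $e_0$ and reverses the other five vectors. So the curvature components with an odd number of indices $0$ vanish, and the Kretschmann scalar is the sum of the squares of the components. By the Gauss equation and \eqref{EWM}, it is therefore at least
$$\tfrac13\Ric(g)(e_0,e_0)^2=\tfrac13\Scal(g)^2,$$
which tends to $+\infty$. The past of this geodesic lies in $\{v<0\}$, so it meets the initial slice in a bounded set.

Step 2 above now applies to $\M\times\T^2$, with the Kretschmann scalar in place of $\Scal(g)$, and shows that this development is maximal. Step 3 gives the incompleteness of future null infinity.
\end{proof}

\appendix

\section{Algebra for the reduced equations}\label{appA}

\subsection{Proof of Lemma \ref{red}}

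Set $\theta=(P/c)\,dt+X\,ds$, $E=|P|^2+|X|^2$ and $j=\Re(P\overline X)$.

\smallskip
\noindent{\bf Step 1:} The wave map. The first and the last equations of \eqref{sys} give
$$d\theta=ia\,\Re\theta\wedge\Im\theta .$$
So $\Re\theta=d\phi$ for some $\phi$, and $e^{-a\phi}\Im\theta$ is closed, hence equal to $d\chi$ for some $\chi$. The last two equations of \eqref{EWM} are equivalent to the real and imaginary parts of
$$\nabla^\mu\theta_\mu+ia(\Im\theta^\mu)\theta_\mu=0 .$$
Multiplied by $wr^2$, this equation reads
$$-c\,\pa_tP+\frac c{r^2}\,\pa_s\Big(\frac{r^2X}c\Big)+ia\,(X\Im X-P\Im P)=0 .$$
Since $\pa_s\log(r^2/c)=w$, it is the second equation of \eqref{sys}.

\smallskip
\noindent{\bf Step 2:} The diagonal equations. Let $\mathcal N=r\sqrt w/c$ be the lapse, and let $e_0,e_1$ be the unit vectors along $\pa_t,\pa_r$. The Einstein tensor satisfies
$$G(e_0,e_0)=\frac{2\pa_rm}{r^2},\quad G(e_1,e_1)=\frac{2\pa_s\log\mathcal N+1-w}{wr^2},\quad G(\pa_t,\pa_r)=\frac{\pa_tw}{rw}.$$
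The corresponding components of $S=2\Phi^*h-(\operatorname{tr}_g\Phi^*h)g$ are $E/(wr^2)$, $E/(wr^2)$ and $2j/(cr)$. The last two equations of \eqref{sys} give
\begin{equation}\label{ms}
\pa_sm=\frac{rE}{2w},\qquad\pa_s\log\mathcal N=\frac{w-1+E}2 .
\end{equation}
So the first two components of $G$ and $S$ agree. The third ones agree exactly when $\mathcal D=0$.

\smallskip
\noindent{\bf Step 3:} The remaining equations. From \eqref{sys},
$$\pa_sj=\frac c2\pa_tE+(2-2w)j,\qquad\pa_s\log\frac r{cw}=2w-2-E .$$
From \eqref{ms} and $1/w=1-2m/r$,
$$\pa_s\pa_tm=\frac r{2w}\pa_tE-E\,\pa_tm .$$
Hence $\pa_s\mathcal D=-E\mathcal D$. So $|\mathcal D|$ is nonincreasing in $s$, and $\mathcal D=0$ by \eqref{D}.

By symmetry, $G-S$ is now of the form $\psi\,r^2d\omega^2$. It is divergence free, by the Bianchi identity and Step 1. Its divergence equals $-2\psi\,dr/r$, so $\psi=0$. \qed

\subsection{The reduction on the torus}

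Let $\mathbf g=g+H_{AB}\,dz_Adz_B$, where $H$ does not depend on $z$ and $\det H=1$. The mixed components of $\Ric(\mathbf g)$ vanish, and the others are
$$\Ric(g)_{\mu\nu}-\tfrac14\operatorname{tr}\big(H^{-1}\pa_\mu H\,H^{-1}\pa_\nu H\big),\qquad-\tfrac12\big[H\,\nabla^\mu(H^{-1}\nabla_\mu H)\big]_{AB}.$$
For \eqref{lift} we have $\operatorname{tr}(H^{-1}dH)^2=8(d\phi^2+e^{4\phi}d\chi^2)$. The second expression vanishes exactly when $H$ is a wave map for this target metric. This gives \eqref{EWM} with $a=2$.

\section{Regularity at the center}\label{appB}

Let $\rho=r^2$, and fix a compact time interval in $(-\infty,0)$. Let $\mathcal B^j$ be the algebra of smooth functions of $t$ and of small $\rho>0$ such that $\pa_t^k\pa_\rho^if$ is bounded for all $k$ and all $i\le j$. The functions \eqref{tilde} belong to $\mathcal B^0$. We show that they belong to every $\mathcal B^j$, which implies that they are smooth up to $\rho=0$.

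Since $\pa_s=2\rho\pa_\rho$, the system \eqref{sys} becomes
\begin{align*}
2\pa_\rho\tilde P&=\tilde c\,\pa_t\tilde X-\tilde w\tilde P+ia(\tilde X\Im\tilde P-\tilde P\Im\tilde X),\\
2\pa_\rho\tilde c&=-\tilde w\tilde c,\\
(2\rho\pa_\rho+3)\tilde X&=\tilde c\,\pa_t\tilde P+ia\tilde P\Im\tilde P-\rho\,(\tilde w\tilde X+ia\tilde X\Im\tilde X),\\
(2\rho\pa_\rho+3)\tilde w&=|\tilde P|^2+\rho\,\big(\tilde w|\tilde P|^2-\tilde w^2+(1+\rho\tilde w)|\tilde X|^2\big).
\end{align*}
For $n>0$, the only bounded solution of $(2\rho\pa_\rho+n)Z=f$ is
$$S_nf(t,\rho)=\frac12\int_0^1\vartheta^{\frac n2-1}f(t,\vartheta\rho)\,d\vartheta .$$
The operator $S_n$ preserves $\mathcal B^j$. Moreover,
$$S_3(\rho f)=\rho S_5f,\qquad\pa_\rho S_3(\rho f)=\tfrac12(f-3S_5f),$$
so that $f\mapsto S_3(\rho f)$ maps $\mathcal B^j$ into $\mathcal B^{j+1}$.

Assume that the four functions are in $\mathcal B^j$. The first two equations give $\tilde P,\tilde c\in\mathcal B^{j+1}$. The right hand sides of the last two equations then belong to $\mathcal B^{j+1}+\rho\mathcal B^j$. Hence $\tilde X,\tilde w\in\mathcal B^{j+1}$, which completes the induction.

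\end{document}
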